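\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ep}{\mathbf e_p}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\vx}{\mathbf x}
\newcommand{\vy}{\mathbf y}
\newcommand{\vz}{\mathbf z}
\newcommand{\vX}{\mathbf X}
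\newcommand{\vY}{\mathbf Y}
\newcommand{\vZ}{\mathbf Z}
\newcommand{\Ex}{\operatorname{\mathbb E}}

\begin{document}

\title[Weil sums over small subgroups]{Weil Sums over Small Subgroups: \\ a Saving of Order $1/n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cG\subseteq\F_p^*$ be a subgroup of order $\tau\ge p^\delta$, where $\delta>0$ is arbitrary, and let $f$ be a polynomial of fixed degree $n\ge 1$. We show that the Weil sum of $f$ over $\cG$ is $O(\tau^{1-4^{-1/\delta}/n})$. The explicit bound of Ostafe, Shparlinski and Voloch needs $\delta>3/7$, and its saving decays factorially with $n$. The main tool is a theorem of Szemer\'edi--Trotter type for hypersurfaces, with exponents that do not depend on the dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Set-up and motivation}
For a prime $p$, write $\ep(z)=\exp(2\pi i z/p)$. We study the sums
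$$
S(\cG;f)=\sum_{g\in\cG}\ep(f(g)),
$$
where $\cG\subseteq\F_p^*$ is a subgroup of order $\tau$ and $f\in\F_p[X]$ has degree $n\ge1$. The notations $U=O(V)$, $U\ll V$ and $V\gg U$ all mean $|U|\le cV$. The constant $c$ may depend on $n$ and on the parameters $j$, $\delta$, $\varepsilon$ when they are present, but on nothing else.

The Weil bound~\cite{Weil} gives $S(\cG;f)\ll p^{1/2}$, which says nothing for $\tau\le p^{1/2}$. For linear $f$, smaller subgroups are well studied. Heath-Brown and Konyagin~\cite{HBK} proved that
\begin{equation}\label{eq:HBK}
S(\cG;aX)\ll\min\{\tau^{3/8}p^{1/4},\ \tau^{5/8}p^{1/8}\},\qquad a\in\F_p^*;
\end{equation}
see~\cite{DB,Shkr1} for later improvements. Bourgain, Glibichuk and Konyagin~\cite{BGK} obtained a power saving whenever $\tau\ge p^\delta$ with a fixed $\delta>0$. Shkredov~\cite[Corollary~16]{Shkr2} gave it the explicit form
\begin{equation}\label{eq:Shkr}
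S(\cG;aX)\ll\tau p^{-\delta/2^{7+2/\delta}}.
\end{equation}

For polynomials of any fixed degree, a power saving in the range $\tau\ge p^\delta$ is due to Bourgain~\cite{Bourg}, with an unspecified exponent. Ostafe, Shparlinski and Voloch~\cite[Theorem~1.1]{OSV} proved the explicit estimate
\begin{equation}\label{eq:OSV}
S(\cG;f)\ll\tau p^{-\eta_n(\varepsilon)},\qquad \tau\ge p^{3/7+\varepsilon},
\end{equation}
in which $\eta_1(\varepsilon)=\eta_2(\varepsilon)=7\varepsilon/27$ and
\begin{equation}\label{eq:eta}
\eta_n(\varepsilon)=\frac{7\varepsilon}{18}\left\lceil\frac{n-2-7\varepsilon/3}{2\eta_{n-1}(\varepsilon)}+3\right\rceil^{-1},\qquad n\ge3.
\end{equation}
Both arguments add the terms of $f$ one at a time and lose at every step. For fixed $\varepsilon$, the recursion~\eqref{eq:eta} gives $\eta_n(\varepsilon)=n^{-(1+o(1))n}$.

Recently Lewko~\cite{Lew1} and, independently, Miao and Xie~\cite{MX} established the Szemer\'edi--Trotter theorem over $\F_p$. Lewko applies it to bilinear sums with the phase $xy+x^2y^2$ over arbitrary sets of size at least $p^{1/3+\varepsilon}$; see also his subsequent work~\cite{Lew2} on the Vinogradov system in finite fields. For a given degree, however, bilinear estimates for arbitrary sets cannot reach every $\delta>0$. Indeed, the sum of $\ep(xy+\dots+x^ny^n)$ over $1\le x,y\le p^{1/(3n)}$ has no cancellation.

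Here we give an explicit bound for every $\delta>0$, with a saving of order $1/n$. Its dependence on $\delta$ is of the same quality as in the linear estimate~\eqref{eq:Shkr}.

\subsection{Approach}
We treat all terms of $f$ at once. If their exponents are $n_1,\dots,n_r$, we need to know how sums of the vectors $(g^{n_1},\dots,g^{n_r})$, $g\in\cG$, spread out in $\F_p^r$. We measure this by the least degree of a hypersurface that contains a substantial proportion of the sums. For $r$ summands this degree is of order $\tau$. We show that each doubling of the number of summands gains a factor $\tau^{1/2}$, whatever the value of $r$, until the degree is of order $p$. Hence $O(4^{1/\delta}r)$ summands suffice, and a moment argument going back to Mordell~\cite{Mord} completes the proof. For $r=1$, a gain of $\tau^{1/2}$ per doubling is also what underlies~\eqref{eq:Shkr}.

The doubling step rests on an incidence bound for hypersurfaces, Lemma~\ref{lem:Inc}, which we prove by Stepanov's method. The auxiliary polynomial is a multidimensional version of the one used by Miao and Xie~\cite{MX} for lines in the plane; see also~\cite{Lew1} and the exposition in~\cite{Yu}. In the plane one concludes by intersecting this polynomial with one derivative. In higher dimension we use instead a zero estimate, Lemma~\ref{lem:Zero}, which is the main new ingredient. Its proof borrows a standard device from transcendence theory~\cite{Falt,Nest,Phil}: a component which survives many differentiations is either invariant or of high multiplicity, and in the second case it lies on a hypersurface of smaller degree.

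\subsection{Main results}
Negative exponents cause no extra difficulty, and a constant term does not affect $|S(\cG;f)|$. So from now on
\begin{equation}\label{eq:f}
f(X)=a_1X^{n_1}+\dots+a_rX^{n_r},\qquad a_1,\dots,a_r\in\F_p^*,
\end{equation}
where $r\ge1$ and $n_1,\dots,n_r$ are distinct nonzero integers of absolute value at most $n$. For an ordinary polynomial of degree $n$ we have $r\le n$.

\begin{thm}\label{thm:Main}
Let $f$ be as in~\eqref{eq:f} and let $\cG\subseteq\F_p^*$ be a subgroup of order $\tau$. For every fixed integer $j\ge0$,
$$
S(\cG;f)\ll\tau\left(\frac{p}{\tau^{2+j/2}}+\frac1\tau\right)^{1/(2^{j+1}r)}.
$$
In particular, if $\tau\ge p^\delta$ for some fixed $\delta>0$, then
\begin{equation}\label{eq:Main}
S(\cG;f)\ll\tau^{1-4^{-1/\delta}/r}.
\end{equation}
\end{thm}

\begin{rem}
Let $\tau=p^{3/7+\varepsilon}\le p^{2/3}$; for larger $\tau$ the Weil bound is stronger than both~\eqref{eq:OSV} and Theorem~\ref{thm:Main}. The choice $j=1$ replaces $\eta_n(\varepsilon)$ in~\eqref{eq:OSV} by
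$$
\frac1r\left(\frac1{56}+\frac{5\varepsilon}{8}\right).
$$
In this range the ceiling in~\eqref{eq:eta} is at least $n$, so $\eta_n(\varepsilon)\le14\varepsilon/(27n)$ for all $n\ge1$. Thus~\eqref{eq:OSV} is improved for every degree. The choice $j=2$ gives $S(\cG;f)\ll\tau^{1-1/(12r)}$ for all $\tau\ge p^{3/7}$.
\end{rem}

\begin{rem}
For $r=2$, $j=1$ and $\tau\le p^{2/3}$ we get
$$
S(\cG;f)\ll\tau^{11/16}p^{1/8}.
$$
This improves the bound $O(\tau^{20/27}p^{1/9})$ for binomial sums~\cite[Lemma~3.7]{OSV} and for Kloosterman sums~\cite[Corollary~2.9]{OSV0}. For $r=1$ and $\tau\le p^{1/2}$, the cases $j=1,2$ are the two bounds in~\eqref{eq:HBK}; the interest of the theorem lies in $r\ge2$.
\end{rem}

The order $1/r$ is the best that the mean value inequality used in~\cite{OSV} could give, even with optimal mean value estimates; see Section~\ref{sec:Comm}.

The proof also applies to short segments of a geometric progression.

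\begin{thm}\label{thm:Short}
Let $f$ be as in~\eqref{eq:f} and fix $\delta>0$. If $\vartheta\in\F_p^*$ has order at least $N$, where $N\ge p^\delta$ is an integer, then
$$
\sum_{x=1}^N\ep(f(\vartheta^x))\ll N^{1-4^{-1/\delta}/(2r)}.
$$
\end{thm}

Finally, we solve systems of diagonal equations in $\cG$ with a number of variables which is linear in the number of equations.

\begin{thm}\label{thm:Waring}
Let $n_1,\dots,n_r$ be as in~\eqref{eq:f}, let $\cG\subseteq\F_p^*$ be a subgroup of order $\tau\ge p^\delta$, and let $p$ be large in terms of $n$ and $\delta>0$. For every integer $k\ge4^{1/\delta}r$ and all $v_1,\dots,v_r\in\F_p$, the system
$$
g_1^{n_i}+\dots+g_k^{n_i}=v_i,\qquad i=1,\dots,r,
$$
has a solution $g_1,\dots,g_k\in\cG$.
\end{thm}

Since $\tau^k\ge p^r$ is necessary, the linear dependence on $r$ is optimal.

All three theorems are trivial or vacuous for bounded $p$, so we assume throughout that $p>n$. We write $\K$ for the algebraic closure of $\F_p$. Products of vectors are taken coordinatewise, and $\langle\cdot,\cdot\rangle$ is the standard bilinear form. We put
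$$
\gamma(t)=(t^{n_1},\dots,t^{n_r}),\qquad\va=(a_1,\dots,a_r),
$$
so that $\gamma(st)=\gamma(s)\gamma(t)$ and $f(t)=\langle\va,\gamma(t)\rangle$.

\section{Algebraic geometry background}

\subsection{Degrees and multiplicities}
All varieties are over $\K$. Let $E,D$ be positive integers. A polynomial on $\A^a\times\A^b$ has \emph{bidegree at most $(E,D)$} if its degree is at most $E$ in the first $a$ variables and at most $D$ in the last $b$. These polynomials form a space of dimension
$$
\binom{E+a}{a}\binom{D+b}{b}.
$$

Let $W\subseteq\A^a\times\A^b$ be an irreducible variety of dimension $w$, with closure $\overline W$ in $\PP^a\times\PP^b$. Let $h_W(E,D)$ be the dimension of the space of restrictions to $W$ of the polynomials of bidegree at most $(E,D)$. Thus vanishing on $W$ imposes $h_W(E,D)$ linear conditions on such a polynomial. Let $\deg_{E,D}W$ be the degree of $\overline W$ under the Segre--Veronese embedding of bidegree $(E,D)$. If $H_1,H_2$ are the hyperplane classes of the two factors, then
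\begin{equation}\label{eq:deg}
\deg_{E,D}W=(EH_1+DH_2)^w\cdot\overline W=\lim_{t\to\infty}\frac{w!}{t^w}\,h_W(tE,tD).
\end{equation}
In particular, $\deg_{E,D}W$ is a form of degree $w$ in $E,D$ with nonnegative coefficients.

An irreducible projective variety of dimension $w$ which spans $\PP^N$ has degree at least $N-w+1$, see~\cite[Corollary~18.12]{Har}. Therefore
\begin{equation}\label{eq:h}
h_W(E,D)\le\deg_{E,D}W+w\le(w+1)\deg_{E,D}W.
\end{equation}

Let $J$ be an ideal of the polynomial ring $\mathcal O$ of $\A^a\times\A^b$, and let $W$ be an irreducible component of its zero set $V(J)$, with prime ideal $\fp=I(W)$. We write $\ell_W(J)$ for the length of $\mathcal O_\fp/J\mathcal O_\fp$. We use B\'ezout's inequality in the following form, which is a special case of~\cite[Proposition~2.3]{Falt}; see also~\cite[Proposition~3.3]{Phil}.

\begin{lem}\label{lem:Bez}
Let $J$ be generated by polynomials of bidegree at most $(E,D)$. Then
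$$
\sum_W\ell_W(J)\deg_{E,D}W\le\binom{a+b}{a}E^aD^b,
$$
where $W$ runs over the irreducible components of $V(J)$ of any one given dimension.
\end{lem}

We also need a standard lower bound for the multiplicity.

\begin{lem}\label{lem:Mult}
Let $W$ be an irreducible component of $V(J)$, let $\fp=I(W)$, and let $\nabla$ be a derivation of $\mathcal O$ with $\nabla\fp\not\subseteq\fp$. If $\nabla^MJ\subseteq\fp$ for some integer $1\le M<p$, then $\ell_W(J)>M$.
\end{lem}

\begin{proof}
Choose $u\in\fp$ with $\nabla u\notin\fp$. If $\ell_W(J)\le M$, then $\fp^M\mathcal O_\fp\subseteq J\mathcal O_\fp$, so $vu^M\in J$ for some $v\notin\fp$. The Leibniz rule gives
$$
\nabla^M(vu^M)\equiv M!\,v\,(\nabla u)^M\not\equiv0\pmod{\fp},
$$
a contradiction.
\end{proof}

\subsection{A zero estimate}\label{sec:Zero}
Put $m_i=|n_i|$ and $\mu(t)=(t^{m_1},\dots,t^{m_r})$. We work in $\A^{r+1}\times\A^r$, with coordinates $(T,\vZ)$ on the first factor and $\vY$ on the second. The map
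$$
\sigma(t,\vx,\vy)=(t,\ \vx+\mu(t)\vy,\ \vy)
$$
is an isomorphism from $\A^1\times\A^{2r}$ onto this space. To each point $\vw=(\vx,\vy)$ of $\A^{2r}$ we attach the curve $\cC_\vw=\sigma(\A^1\times\{\vw\})$. For a polynomial $F(T,\vZ,\vY)$, let
$$
\cR(F)=\{\vw\in\A^{2r}:~F\text{ vanishes on }\cC_\vw\}.
$$

If $F\ne0$ has bidegree at most $(E,D)$, then
\begin{equation}\label{eq:Phi}
F\circ\sigma=\sum_{i=0}^{nE}\Phi_i(\vX,\vY)T^i,\qquad\deg\Phi_i\le E+D,
\end{equation}
where not all $\Phi_i$ are zero, and $\cR(F)$ is the set of their common zeros. So $\cR(F)$ lies on a hypersurface of degree at most $E+D$. When $E$ is much larger than $D$, one can do far better.

\begin{lem}\label{lem:Zero}
Let $F\ne0$ have bidegree at most $(E,D)$, where $nE<p$. Then some nonzero polynomial of degree $O(\sqrt{ED}+D)$ vanishes on $\cR(F)$.
\end{lem}

\begin{proof}
Let $M$ and $L$ be large integers, to be chosen in terms of $n$ only. The implied constants in this proof do not depend on them. Replacing $D$ by $\max\{D,M\}$, we may assume $D\ge M$. We keep $D$ fixed and prove, by induction on $E$, that the degree can be taken to be at most
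\begin{equation}\label{eq:Ind}
14L\sqrt{ED}+2D.
\end{equation}
For $E\le D$ this follows from~\eqref{eq:Phi}. So let $E>D$, and note that then $M<p$.

\smallskip
\emph{Step 1: covering the curves.} The derivation
$$
\nabla=\frac{\partial}{\partial T}+\sum_{i=1}^rm_iT^{m_i-1}Y_i\frac{\partial}{\partial Z_i}
$$
satisfies $(\nabla G)\circ\sigma=\partial(G\circ\sigma)/\partial T$ for every $G$, and it raises bidegrees by at most $(n,1)$. For $0\le i\le2r$ put
$$
J_i=(F,\nabla F,\dots,\nabla^{iM}F),\qquad V_i=V(J_i).
$$
Then
$$
V_0\supseteq V_1\supseteq\dots\supseteq V_{2r}\supseteq\sigma(\A^1\times\cR(F)).
$$
Let $\cW$ be the set of varieties $W$ which are irreducible components of both $V_i$ and $V_{i+1}$ for some $i<2r$. For each of them fix such an index $i(W)$.

We claim that every curve $\cC_\vw$ with $\vw\in\cR(F)$ lies on some $W\in\cW$. Let $d_i$ be the largest dimension of a component of $V_i$ containing $\cC_\vw$. Since $2r\ge d_0\ge\dots\ge d_{2r}\ge1$, we have $d_i=d_{i+1}$ for some $i$. A component of $V_{i+1}$ of this dimension which contains $\cC_\vw$ is then also a component of $V_i$, as claimed.

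Since $M\le D<E$, the generators of each $J_i$ have bidegree at most $(cE,cD)$ with $c=2rn+1$. Applying Lemma~\ref{lem:Bez} to each $J_i$ and each dimension, we obtain
\begin{equation}\label{eq:Total}
\sum_{W\in\cW}\ell_W(J_{i(W)})\deg_{E,D}W\ll E^{r+1}D^r.
\end{equation}
Call $W\in\cW$ \emph{invariant} if $\nabla I(W)\subseteq I(W)$.

\smallskip
\emph{Step 2: the components which are not invariant.} For such $W$ and $i=i(W)$ we have $\nabla^MJ_i\subseteq J_{i+1}\subseteq I(W)$, so $\ell_W(J_i)>M$ by Lemma~\ref{lem:Mult}. By~\eqref{eq:h} and~\eqref{eq:Total},
$$
\sum_{W\text{ not invariant}}h_W(E,D)\ll M^{-1}E^{r+1}D^r.
$$
The polynomials of bidegree at most $(\lfloor E/2\rfloor,D)$ form a space of dimension $\gg E^{r+1}D^r$. Hence, if $M$ is large enough, one of them, say $F_1\ne0$, vanishes on all these components. By the induction hypothesis, there is a polynomial $R_1\ne0$ which vanishes on $\cR(F_1)$ and satisfies
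\begin{equation}\label{eq:R1}
\deg R_1\le14L\sqrt{ED/2}+2D.
\end{equation}

\smallskip
\emph{Step 3: the degree of an invariant component.} Let $W$ be invariant. Then $\nabla^kF$ vanishes on $W$ for every $k\ge0$. So if $\sigma(t,\vw)\in W$, the polynomial $F(\sigma(T,\vw))$ and all its derivatives vanish at $T=t$. Its degree is at most $nE<p$, so it is zero. Therefore
$$
W\subseteq\sigma(\A^1\times\cR(F))\subseteq V_{i(W)}.
$$
As $W$ is a component of $V_{i(W)}$, it follows that $W=\sigma(\A^1\times U)$ for an irreducible component $U$ of $\cR(F)$. Let $w=\dim U\le2r-1$, and put
$$
\widetilde U=\{(\vx,\vx+\vy):~(\vx,\vy)\in U\}\subseteq\A^r\times\A^r.
$$

For $t=0,1$, the slice $W_t=\sigma(\{t\}\times U)$ is the intersection of $W$ with the hyperplane $T=t$. Its closure is thus a component of an effective cycle representing $H_1\cdot\overline W$, and~\eqref{eq:deg} gives
\begin{equation}\label{eq:Slice}
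\deg_{E,D}W\ge E\,(EH_1+DH_2)^w\cdot H_1\cdot\overline W\ge E\deg_{E,D}W_t.
\end{equation}
The variety $\widetilde U$ is the isomorphic image of $W_0$ under $(\vZ,\vZ+\vY)$, and of $W_1$ under $(\vZ-\vY,\vZ)$. Pulling back polynomials and using $D\le E$, we get for every positive integer $q$
\begin{align*}
h_{\widetilde U}(qE,qD)&\le h_{W_0}(2qE,2qD),\\
h_{\widetilde U}(qD,qE)&\le h_{W_1}(2qE,2qD).
\end{align*}
Letting $q\to\infty$ and using~\eqref{eq:deg} and~\eqref{eq:Slice}, we see that both $\deg_{E,D}\widetilde U$ and $\deg_{D,E}\widetilde U$ are at most $2^wE^{-1}\deg_{E,D}W$. Now $\deg_{E,D}\widetilde U$ is a form of degree $w$ with nonnegative coefficients, and
$$
E^iD^{w-i}+D^iE^{w-i}\ge2(ED)^{w/2}.
$$
Adding the two bounds, we conclude that
\begin{equation}\label{eq:Sym}
(ED)^{w/2}\deg_{1,1}\widetilde U\le2^wE^{-1}\deg_{E,D}W.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Let $B=L\lceil\sqrt{ED}\,\rceil$. For an invariant $W$, the bounds~\eqref{eq:h} and~\eqref{eq:Sym}, with $w\le2r-1$, give
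$$
h_{\widetilde U}(B,B)\ll B^w\deg_{1,1}\widetilde U\ll L^{2r-1}E^{-1}\deg_{E,D}W.
$$
By~\eqref{eq:Total}, the sum of these quantities is $O(L^{2r-1}(ED)^r)$. The polynomials on $\A^r\times\A^r$ of bidegree at most $(B,B)$ form a space of dimension $\gg L^{2r}(ED)^r$. If $L$ is large enough, a nonzero one vanishes on every $\widetilde U$. After a linear change of variables we obtain $R_0\ne0$ which vanishes on every $U$ and has degree at most $2B\le4L\sqrt{ED}$.

Let $\vw\in\cR(F)$, and take $W\in\cW$ containing $\cC_\vw$. If $W$ is invariant, then $R_0(\vw)=0$. Otherwise $\vw\in\cR(F_1)$ and $R_1(\vw)=0$. Hence $R_0R_1$ vanishes on $\cR(F)$. By~\eqref{eq:R1} and the inequality $4+14/\sqrt2<14$, its degree is at most~\eqref{eq:Ind}.
\end{proof}

\section{Incidences, diagonal equations and exponential sums}

\subsection{An incidence bound for hypersurfaces}
For $r=1$, the next lemma concerns the points lying on at least $s$ out of $\tau d$ lines. The Szemer\'edi--Trotter theorem~\cite{Lew1,MX} bounds their number by $O(\tau^2d^2/s^3)$, so they lie on a curve of degree $O(\tau d/s^{3/2})$. In this last form the statement holds in every dimension.

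\begin{lem}\label{lem:Inc}
There is a constant $c_0>0$, depending only on $n$, with the following property. Let $\cB\subseteq\K^*$ have $\tau$ elements, and let $P\in\K[Z_1,\dots,Z_r]$ be a nonzero polynomial of degree at most $d$. Let $s$ be a real number with
$$
1\le s\le\sqrt{\tau d}\qquad\text{and}\qquad\tau d/s\le c_0p.
$$
Then some nonzero polynomial of degree $O(\tau d/s^{3/2})$ vanishes at all $(\vx,\vy)\in\K^{2r}$ for which
$$
\#\{\theta\in\cB:~P(\vx+\gamma(\theta)\vy)=0\}\ge s.
$$
\end{lem}

\begin{proof}
If $n_i<0$, then $x_i+\theta^{n_i}y_i=\theta^{n_i}(y_i+\theta^{m_i}x_i)$. We interchange $x_i$ and $y_i$ for these $i$ and absorb the factors $\theta^{n_i}$ into $P$. The equation then takes the form
\begin{equation}\label{eq:Ptheta}
P_\theta(\vx+\mu(\theta)\vy)=0,
\end{equation}
with nonzero polynomials $P_\theta$ of degree at most $d$.

Let $C\ge1$ be a large constant, and put
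$$
E=\lceil C\tau d/s\rceil,\qquad D=\lfloor nE/s\rfloor+1.
$$
Since $s^2\le\tau d$, we have $E\ge s$, and so $nE/s<D\le2nE/s$. For $F(T,\vZ,\vY)$ of bidegree at most $(E,D)$ and $\theta\in\cB$, expand
$$
F\bigl(\theta+T,\ \vZ+(\mu(\theta+T)-\mu(\theta))\vY,\ \vY\bigr)=\sum_{k\ge0}F_{\theta,k}(\vZ,\vY)T^k.
$$
Every coordinate of $\mu(\theta+T)-\mu(\theta)$ is divisible by $T$. Hence $F_{\theta,k}$ has degree at most $E$ in $\vZ$ and at most $D+k$ in $\vY$. We require that
\begin{equation}\label{eq:Div}
P_\theta(\vZ)\mid F_{\theta,k}(\vZ,\vY),\qquad\theta\in\cB,\quad0\le k<D.
\end{equation}

Among the polynomials in $\vZ$ of degree at most $E$, the multiples of $P_\theta$ have codimension at most $d\binom{E+r-1}{r-1}$. So the number of linear conditions imposed by~\eqref{eq:Div} is at most
$$
\tau D\cdot d\binom{E+r-1}{r-1}\binom{2D+r}{r}\ll\frac{\tau d}{s}E^rD^r\le C^{-1}E^{r+1}D^r,
$$
with an implied constant independent of $C$. There are $\gg E^{r+1}D^r$ unknown coefficients. We can therefore fix $C$, depending only on $n$, so that~\eqref{eq:Div} has a solution $F\ne0$.

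Suppose that $\vw=(\vx,\vy)$ satisfies~\eqref{eq:Ptheta}, and let $\vz=\vx+\mu(\theta)\vy$. Then
$$
F(\sigma(\theta+T,\vw))=\sum_{k\ge0}F_{\theta,k}(\vz,\vy)T^k
$$
is divisible by $T^D$. If this happens for at least $s$ values of $\theta$, then $F(\sigma(T,\vw))$ has at least $sD>nE$ zeros, counted with multiplicity. By~\eqref{eq:Phi} it is zero, that is, $\vw\in\cR(F)$.

With $c_0=1/(4nC)$ we have $nE\le2nC\tau d/s<p$. Lemma~\ref{lem:Zero} now applies, and $\sqrt{ED}+D\ll E/s^{1/2}\ll\tau d/s^{3/2}$.
\end{proof}

\subsection{Non-concentration on hypersurfaces}\label{sec:Walk}
Let $\cA,\cB\subseteq\F_p^*$ be arbitrary sets with
$$
\#\cA\ge\#\cB=\tau\ge1.
$$
We define random vectors $\xi_0,\xi_1,\ldots$ in $\F_p^r$ by
$$
\xi_0=\gamma(g_1)+\dots+\gamma(g_r),\qquad\xi_{j+1}=\xi_j+\gamma(\theta)\xi_j'.
$$
Here $g_1,\dots,g_r$ are independent and uniform on $\cA$. At each step, $\xi_j'$ is a copy of $\xi_j$, the multiplier $\theta$ is uniform on $\cB$, and $\xi_j,\xi_j',\theta$ are independent. Unfolding the recursion gives
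\begin{equation}\label{eq:Unfold}
\xi_j=\sum_{i=1}^k\gamma(t_ig_i),\qquad k=2^jr.
\end{equation}
In this formula $g_1,\dots,g_k$ are independent and uniform on $\cA$, the vector $(t_1,\dots,t_k)$ is independent of them, and each $t_i$ is a product of at most $j$ elements of $\cB$. Put
$$
\lambda_j=\min\{p,\ \tau^{1+j/2}\}.
$$

\begin{lem}\label{lem:Spread}
Fix $j\ge0$. For every nonzero $P\in\K[Z_1,\dots,Z_r]$ of degree at most $d$,
$$
\Pr\bigl(P(\xi_j)=0\bigr)\ll(d/\lambda_j)^{3/5}+\tau^{-1/2}.
$$
\end{lem}

\begin{proof}
For real $d>0$, let $\omega_j(d)$ be the maximum of this probability over all such $P$. It is zero for $d<1$, so we assume $d\ge1$.

The power sums $X_1^{n_i}+\dots+X_r^{n_i}$, $i=1,\dots,r$, have the Jacobian $\det(n_iX_k^{n_i-1})$. It is nonzero, since $p>n$ and the monomials in its expansion are distinct. So these power sums are algebraically independent over $\K$, and $P(\gamma(X_1)+\dots+\gamma(X_r))$ is a nonzero Laurent polynomial. After clearing denominators it has degree $O(d)$, and the Schwartz--Zippel lemma gives $\omega_0(d)\ll d/\tau$. As $\omega_0(d)\le1$, this proves the case $j=0$. Conditioning on $\theta$ and $\xi_j'$ shows that $\omega_{j+1}(d)\le\omega_j(d)$. Hence, for all $j$,
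\begin{equation}\label{eq:SZ}
\omega_j(d)\ll d/\tau.
\end{equation}

For a nonzero polynomial $R(\vX,\vY)$ of degree at most $e$, we also have
\begin{equation}\label{eq:Pair}
\Pr\bigl(R(\xi_j,\xi_j')=0\bigr)\le2\omega_j(e).
\end{equation}
Indeed, fix a nonzero coefficient of $R$ as a polynomial in $\vY$. It vanishes at $\xi_j$ with probability at most $\omega_j(e)$, and otherwise $R(\xi_j,\vY)$ is a nonzero polynomial.

Now assume the lemma for $j$. We may suppose that $d\le c_0^2p$, since otherwise the bound for $j+1$ is trivial. Then $\sqrt{\tau d}\le c_0p$. Let $\nu$ be the number of $\theta\in\cB$ with $P(\xi_j+\gamma(\theta)\xi_j')=0$, so that
\begin{equation}\label{eq:Layer}
\Pr\bigl(P(\xi_{j+1})=0\bigr)=\frac1\tau\sum_{s=1}^\tau\Pr(\nu\ge s).
\end{equation}
We split this sum into three ranges.

The terms with $s<\tau d/(c_0p)$ contribute $O(d/p)$ to~\eqref{eq:Layer}.

If $\tau d/(c_0p)\le s\le\sqrt{\tau d}$, then Lemma~\ref{lem:Inc}, the bound~\eqref{eq:Pair} and the induction hypothesis give
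$$
\Pr(\nu\ge s)\ll\left(\frac{\tau d}{s^{3/2}\lambda_j}\right)^{3/5}+\tau^{-1/2}.
$$
Since $\sum_{s\le\tau}s^{-9/10}\ll\tau^{1/10}$, these terms contribute
$$
O\left(\left(\frac{d}{\tau^{1/2}\lambda_j}\right)^{3/5}+\tau^{-1/2}\right).
$$

If $\sqrt{\tau d}<s\le\tau$, we apply Lemma~\ref{lem:Inc} with $\sqrt{\tau d}$ in place of $s$. The resulting polynomial has degree $O((\tau d)^{1/4})=O(\tau^{1/2})$. So $\Pr(\nu\ge s)\ll\tau^{-1/2}$ by~\eqref{eq:Pair} and~\eqref{eq:SZ}.

Finally, $\lambda_{j+1}\le\min\{p,\tau^{1/2}\lambda_j\}$ and $d/p\ll(d/p)^{3/5}$. The three contributions together give the bound for $j+1$.
\end{proof}

\begin{cor}\label{cor:Sets}
Fix $j\ge0$. For every set $\cZ\subseteq\F_p^r$,
$$
\Pr(\xi_j\in\cZ)\ll\left(\frac{(\#\cZ)^{1/r}}{\lambda_j}\right)^{3/5}+\tau^{-1/2}.
$$
\end{cor}

\begin{proof}
There are more than $\#\cZ$ monomials of degree at most $(\#\cZ)^{1/r}$ in each variable. So a nonzero polynomial of degree at most $r(\#\cZ)^{1/r}$ vanishes on $\cZ$, and Lemma~\ref{lem:Spread} applies.
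\end{proof}

\subsection{Diagonal equations and averages of exponential sums}
For a nonempty set $\cB\subseteq\F_p^*$, let $Q_k(\cB)$ be the number of solutions to
$$
\gamma(g_1)+\dots+\gamma(g_k)=\gamma(g_{k+1})+\dots+\gamma(g_{2k}),\qquad g_1,\dots,g_{2k}\in\cB,
$$
and let
$$
\varphi_\cB(\vb)=\frac1{\#\cB}\sum_{g\in\cB}\ep(\langle\vb,\gamma(g)\rangle),\qquad\vb\in\F_p^r.
$$
The only mean value we need is the following variant of Mordell's estimate~\cite{Mord}.

\begin{lem}\label{lem:Mord}
If $\#\cB=\tau$, then $Q_r(\cB)\ll\tau^r$.
\end{lem}

\begin{proof}
First consider the solutions for which $\gamma(g_1),\dots,\gamma(g_{2r})$ do not span $\F_p^r$. Their span is generated by $r-1$ of them, and the corresponding variables can be chosen in $O(\tau^{r-1})$ ways. For each choice, fix a nonzero vector $\vb$ orthogonal to the span. Every other variable is one of the at most $2n$ roots of $\langle\vb,\gamma(X)\rangle$. So there are $O(\tau^{r-1})$ such solutions.

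In any other solution, some $r$ of the vectors $\gamma(g_k)$ are linearly independent. We choose their positions and the values of the other $r$ variables in $O(\tau^r)$ ways. What remains is a system of $r$ equations in $r$ unknowns, whose Jacobian $\det(\pm n_ig_k^{n_i-1})$ is nonzero at our solution. The solution is therefore isolated. After clearing denominators, B\'ezout's theorem leaves $O(1)$ possibilities for it.
\end{proof}

We write
$$
\Delta_j(\tau)=\frac{p}{\tau^{2+j/2}}+\frac1\tau.
$$

\begin{lem}\label{lem:Avg}
In the setting of Section~\ref{sec:Walk}, fix $j\ge0$ and let $k$ and $t_1,\dots,t_k$ be as in~\eqref{eq:Unfold}. Let $h$ be uniform on $\cB$ and independent of all other variables. Then
$$
\Ex\prod_{i=1}^k\varphi_\cA\bigl(\va\gamma(ht_i)\bigr)\ll\Delta_j(\tau)^{1/2}.
$$
\end{lem}

\begin{proof}
By~\eqref{eq:Unfold}, the left hand side equals
$$
\Ex\ep\left(\sum_{i=1}^kf(ht_ig_i)\right)=\Ex\varphi_\cB(\va\xi_j).
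$$
For $u>0$ let $\cZ_u=\{\vz\in\F_p^r:~|\varphi_\cB(\va\vz)|>u\}$. All $a_i$ are nonzero, so orthogonality and Lemma~\ref{lem:Mord} give
$$
u^{2r}\#\cZ_u\le\sum_{\vb\in\F_p^r}|\varphi_\cB(\vb)|^{2r}=p^r\tau^{-2r}Q_r(\cB)\ll(p/\tau)^r.
$$
Put $u_0=(p/(\tau\lambda_j))^{1/2}$, so that $\tau^{-1/2}\le u_0\le\Delta_j(\tau)^{1/2}$. By Corollary~\ref{cor:Sets},
$$
\Pr(\xi_j\in\cZ_u)\ll(u_0/u)^{6/5}+\tau^{-1/2}.
$$
Therefore
\begin{align*}
\Ex|\varphi_\cB(\va\xi_j)|&=\int_0^1\Pr(\xi_j\in\cZ_u)\,du\\
&\ll u_0+\int_{u_0}^\infty(u_0/u)^{6/5}\,du+\tau^{-1/2}\ll u_0,
\end{align*}
as required.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{thm:Main}}
We apply Lemma~\ref{lem:Avg} with $\cA=\cB=\cG$. Since $ht_i\in\cG$, each of the $k=2^jr$ factors equals $S(\cG;f)/\tau$. Hence
$$
\left(|S(\cG;f)|/\tau\right)^{2^jr}\ll\Delta_j(\tau)^{1/2},
$$
which is the first assertion.

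Now let $\tau\ge p^\delta$. Then $\delta<1$, so $j=\lceil2/\delta\rceil-3$ is nonnegative. Since $p\le\tau^{(j+3)/2}$ and $j+2<2/\delta$, we have
\begin{equation}\label{eq:Choice}
\Delta_j(\tau)\le2\tau^{-1/2}\qquad\text{and}\qquad2^{j+2}<4^{1/\delta}.
\end{equation}
This gives~\eqref{eq:Main}. \qed

\subsection{Proof of Theorem~\ref{thm:Short}}
Again let $j=\lceil2/\delta\rceil-3$ and $k=2^jr$. Put $\cA=\{\vartheta^x:~1\le x\le N\}$ and $\beta=|\varphi_\cA(\va)|$. The sum to be estimated has absolute value $\beta N$, and we may assume $\beta>0$. Choose $c\in(0,1)$, depending only on $j$ and $r$, with $(1+2(j+1)c)^k\le3/2$. Let
$$
\tau=\lceil c\beta N\rceil\le N,\qquad\cB=\{\vartheta^u:~0\le u<\tau\}.
$$

In Lemma~\ref{lem:Avg}, each $ht_i$ equals $\vartheta^u$ for some $u$ with $0\le u\le(j+1)c\beta N$. Shifting the range of summation by $u$ changes our sum by at most $2u$, so
$$
\left|\varphi_\cA\bigl(\va\gamma(ht_i)\bigr)-\varphi_\cA(\va)\right|\le2(j+1)c\beta.
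$$
Thus the product in Lemma~\ref{lem:Avg} always differs from $\varphi_\cA(\va)^k$ by at most $\beta^k/2$. It follows that
$$
\beta^{2k}\ll\Delta_j(\tau)\ll\beta^{-2-j/2}\Delta_j(N).
$$
As $2+j/2\le2k$ and $\beta\le1$, we get $\beta^{4k}\ll\Delta_j(N)$. By~\eqref{eq:Choice} with $N$ in place of $\tau$,
$$
\beta\ll N^{-1/(2^{j+3}r)}\le N^{-4^{-1/\delta}/(2r)},
$$
which proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:Waring}}
Take $\cA=\cB=\cG$ and $j=\lceil2/\delta\rceil-2$, so that $\lambda_j=p$. Let $\cZ$ be the set of sums of $2^jr$ vectors $\gamma(g)$, $g\in\cG$. By~\eqref{eq:Unfold} we have $\Pr(\xi_j\in\cZ)=1$. Hence Corollary~\ref{cor:Sets} gives $\#\cZ\gg p^r$ for large $p$.

For $\vb\ne\mathbf 0$, the Laurent polynomial $\langle\vb,\gamma(X)\rangle$ has between $1$ and $r$ terms, so $\varphi_\cG(\vb)\ll\tau^{-4^{-1/\delta}/r}$ by~\eqref{eq:Main}. Let $\vv\in\F_p^r$. By orthogonality and Parseval's identity, the number of representations $\vv=\vz_1+\vz_2+\gamma(g)$ with $\vz_1,\vz_2\in\cZ$ and $g\in\cG$ is
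$$
\tau\,\#\cZ\left(\frac{\#\cZ}{p^r}+O\left(\tau^{-4^{-1/\delta}/r}\right)\right).
$$
This is positive for large $p$. So every vector is a sum of $2^{j+1}r+1$ vectors $\gamma(g)$, and hence also of any larger number of them. Since $2^{j+1}<4^{1/\delta}$, every integer $k\ge4^{1/\delta}r$ is at least $2^{j+1}r+1$. \qed

\section{Comments}\label{sec:Comm}

The proof of~\eqref{eq:OSV} passes from mean values to individual sums through the inequality
\begin{equation}\label{eq:MV}
|S(\cG;f)|^{2k\ell}\le p^r\tau^{2k\ell-2k-2\ell}Q_k(\cG)Q_\ell(\cG),
\end{equation}
see~\cite[Lemma~3.1]{OSV}. Let $\tau=p^\delta$ and $\rho=r/\delta$. The diagonal solutions and the Cauchy inequality show that $Q_k(\cG)\ge\tau^{2k-\min\{k,\rho\}}$. Moreover,
$$
\min\{k,\rho\}+\min\{\ell,\rho\}-\rho\le k\ell/\rho.
$$
So no choice of $k$ and $\ell$ in~\eqref{eq:MV} can give a bound below $\tau^{1-\delta/(2r)}$. Theorem~\ref{thm:Main} attains this saving up to a factor depending only on $\delta$. For $\tau$ of order $p^{1/2}$ it gives $O(\tau^{1-1/(8r)})$, while the limit of~\eqref{eq:MV} is $\tau^{1-1/(4r)}$.

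This is a limit of the method, and we do not claim that~\eqref{eq:Main} is sharp. By analogy with the Weil bound, one expects $S(\cG;f)\ll\tau^{1-\eta(\delta)}$ with $\eta(\delta)>0$ independent of $n$. We have not been able to prove this for any $\delta\le1/2$. Nor does our argument replace $4^{-1/\delta}$ by a power of $\delta$.

Finally, the argument uses that the dilates $f(hX)$ span a space of bounded dimension. It therefore leaves open the question from~\cite[Section~5]{OSV} about sums with $(aX+b)^{-1}$, $ab\ne0$.

\end{document}
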